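\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Kr}{\mathsf{K}}
\newcommand{\Tr}{\operatorname{Tr}}
\def\P{\mathcal{P}}
\def\phi{\varphi}

\begin{document}

\title[Calder\'on--Zygmund estimates for concave equations]{Calder\'on--Zygmund estimates for concave fully nonlinear equations in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every concave uniformly elliptic operator $F$, we show that the exponents $p>1$ for which the $W^2_p$ estimate for $-F(D^2u)=f$ holds form an open half line $(p_F,\infty)$, and we prove a restricted weak type estimate at $p_F$. The obstruction comes only from the negative part of $f$. When $f\ge0$, the estimate holds for all $p>1$ and is of weak type $(1,1)$, as for the Laplacian. These estimates follow from a single pointwise inequality. We compute $p_F$ for all operators in the plane and for the Pucci operators, and we answer two questions of Dong and Kitano.
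\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the equation
\begin{equation}\label{eq}
-F(D^2u)=f\quad\mbox{in }B_1\subset\R^n,\qquad n\ge2,
\end{equation}
where $F$ is concave, $F(0)=0$, and
\[
\P^-(X-Y)\le F(X)-F(Y)\le\P^+(X-Y).
\]
Here $\P^-(X)=\lambda\Tr X^+-\Lambda\Tr X^-$ and $\P^+(X)=-\P^-(-X)$, with $0<\lambda\le\Lambda$. Convex operators are covered by changing the sign of $u$. We ask for which $p$ the estimate
\begin{equation}\label{CZ}
\|D^2u\|_{L_p(B_{1/2})}\le C\big(\|f\|_{L_p(B_1)}+\|u\|_{L_1(B_1)}\big)
\end{equation}
holds for all solutions $u\in C^2(\overline{B_1})$.

We attach to $F$ an exponent $p_F\in[1,n]$ and prove the following.
\begin{itemize}
\item[(1)] For $1<p<\infty$, \eqref{CZ} holds if and only if $p>p_F$. At the endpoint, the $L_{p_F,1}$ norm of $f$ controls the $L_{p_F,\infty}$ norm of $D^2u$.
\item[(2)] If $f\ge0$, then \eqref{CZ} holds for \emph{every} $1<p<\infty$, and the $L_1$ norm of $f$ controls the $L_{1,\infty}$ norm of $D^2u$.
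\item[(3)] The exponent $p_F$ is explicit for every $F$ when $n=2$, and for $\P^-$ in every dimension.
\end{itemize}
See Corollary \ref{c:main} and Theorems \ref{t:fail} and \ref{t:val}. The estimates in (1) and (2) come from our main result, Theorem \ref{t:main}, which bounds a sharp function of the Hessian pointwise:
\[
(D^2u)^\#\le C\big(\M_1f^++\M_{p_F}f^-+\|u\|_{L_1(B_1)}\big).
\]
Here $\M_1$ is the Hardy--Littlewood maximal operator and $\M_p$ is its $L_{p,1}$ analogue. For the Laplacian $p_F=1$, and this is the classical sharp function bound for singular integrals \cite{AP}.

Caffarelli \cite{C} proved the $W^2_p$ estimate for $p>n$. Escauriaza \cite{E} extended it to $p>n-\varepsilon$, using the reverse H\"older inequality of Fabes and Stroock \cite{FS}. Campanato type estimates were obtained by Caffarelli and Huang \cite{CH}, and a sharp function approach was developed by Krylov and by Dong, Krylov, and Li \cite{DKL}. These results place the same integrability condition on both parts of $f$.

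Escauriaza's argument starts from the $L_p$ maximum principle, whose best exponent is the subject of Pucci's conjecture \cite{P}. The planar case is due to Astala, Iwaniec, and Martin \cite{AIM}; see also \cite{MTY}. The conjecture was recently proved in all dimensions by Chen, Trudinger, and Wang \cite{CTW} and by Hung and Wu \cite{HW}. The paper \cite{CTW} also finds the best exponent under the condition $\lambda I\le a\le\Lambda I$. These works concern particular classes of coefficients, and a maximum principle requires $p>n/2$. Our estimates apply to every $F$ and do not involve the exponent $n/2$.

Dong and Kitano \cite{DK} discovered that \eqref{CZ} holds for $\P^-$ at $p=1$ when $\lambda<\Lambda$, although it fails at the Pucci exponents $k\Lambda/(\lambda(k-1)+\Lambda)$, $2\le k\le n$. They asked whether it fails only at these points, on an interval containing them, or on some other set. We show that it fails exactly on an explicit interval $(1,p_*]$. They also asked whether there is a stable notion of solution for $f\in L_1$, even for $f\ge0$. Theorem \ref{t:torus} provides one for nonnegative data, and shows that none exists when the data may change sign.

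The proofs rest on three observations. First, $p_F$ can be read off from a quasiconvex envelope, and quasiconvexity yields a bound at $p_F$ itself, although the value of $p_F$ is unknown. Second, subsolutions of a concave equation can be mollified, so $f^+$ is needed only in $L_1$. Third, for $p\le p_F$ every subsolution is a limit of solutions whose free terms converge in $L_p$.

Section 2 fixes the notation and lists the results we quote. In Section 3 we define $p_F$ and prove the endpoint bound for invariant densities. Section 4 contains the pointwise inequality. In Section 5 we prove the negative results and compute $p_F$. Section 6 treats equations on the torus.

\section{Notation}
We use the following notation.
\begin{itemize}
\item $\Sy$ is the space of symmetric $n\times n$ matrices, $a:X=\Tr(aX)$, and $|X|$ is the operator norm.
\item $\T^n=\R^n/\mathbb Z^n$, and $p'=p/(p-1)$.
\item $\|g\|_{L_{p,1}(B)}=\int_0^\infty|B\cap\{|g|>t\}|^{1/p}dt$, and $L_{p,\infty}$ is weak $L_p$.
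\item $\|g\|_{p,B}=|B|^{-1/p}\|g\|_{L_p(B)}$ and $[g]_{p,B}=|B|^{-1/p}\|g\|_{L_{p,1}(B)}$ are averages. We have $[g]_{p,B}\le C_{p,q}\|g\|_{q,B}$ for $q>p$.
\item $g^\rho$ is the standard mollification of $g$ at scale $\rho$.
\item $C$ depends only on $n,\lambda,\Lambda$ and the exponents involved.
\end{itemize}

The recession function of $F$ is
\[
F_\infty(X)=\lim_{t\to\infty}t^{-1}F(tX)=\min_{a\in\A}a:X,
\]
where $\A$ is a compact convex subset of $\{\lambda I\le a\le\Lambda I\}$. All supergradients of $F$ lie in $\A$. The operators
\begin{equation}\label{shift}
X\mapsto t^{-1}\big(F(Y+tX)-F(Y)\big),\qquad t>0,\ Y\in\Sy,
\end{equation}
satisfy the same assumptions as $F$ and have the same recession function.

Let $X(x)$ be continuous on a closed ball or on $\T^n$, and let $\beta>0$. Averaging supergradients with a fine partition of unity, we find a smooth $\A$-valued function $a(x)$ such that
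\begin{equation}\label{super}
F(Y)\le F(X(x))+a(x):(Y-X(x))+\beta\quad\mbox{for all }Y\in\Sy.
\end{equation}
We write $L=a(x):D^2$.

We use the weak Harnack inequality, with exponent $\varepsilon\in(0,1)$, and the local maximum principle \cite[Theorems 9.22 and 9.20]{GT}. From \cite{CC} we use the solvability of the Dirichlet problem, the Evans--Krylov estimate, and Caffarelli's $W^2_{2n}$ estimate. By \cite[Theorem 3.1]{DK}, there is $\delta_0>0$ such that
\begin{equation}\label{DK}
Lz\le0\mbox{ in }B_{3/4}\quad\Longrightarrow\quad\|D^2z\|_{L_{\delta_0}(B_{1/2})}\le C\|z\|_{L_\infty(B_{3/4})}.
\end{equation}

Finally, we recall two periodic problems. For $A\in\Sy$ and $g\in C^\infty(\T^n)$, there are $c=c(A,g)\in\R$ and $\phi\in C^2(\T^n)$ with
\begin{equation}\label{cell}
F(A+D^2\phi)=g-c;
\end{equation}
see \cite{Ev} and \cite[Chapter 8]{CC}. If $\psi\in C^2(\T^n)$ and $F(A+D^2\psi)\le\tilde g$, then a maximum point of $\phi-\psi$ gives $c\ge\min(g-\tilde g)$. In particular $c$ is unique and continuous in $g$.

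Each $a\in C^\infty(\T^n;\A)$ has an \emph{invariant density}: a smooth $m>0$ with $\int m=1$ and $\int mL\phi=0$ for all periodic $\phi$. For $0\le g\in C^\infty(\T^n)$ and $\gamma=\int gm$, the Fredholm alternative and the weak Harnack inequality give a periodic $h$ with
\begin{equation}\label{corr}
Lh=\gamma-g,\qquad\min h=0,\qquad\|h\|_{L_\varepsilon(\T^n)}\le C\gamma.
\end{equation}

\section{Critical Exponent and Invariant Densities}
The exponent $p_F$ depends only on $F_\infty$, so in this section we assume $F=F_\infty$.

\begin{dfn}
For $1\le p<\infty$ and $A\in\Sy$, let
\[
V_p(A)=\inf_{\phi\in C^2(\T^n)}\int_{\T^n}\big(F(A+D^2\phi)^+\big)^pdx,\qquad p_F=\inf\{p\ge1:V_p(I)>0\}.
\]
\end{dfn}
The function $V_p^{1/p}$ is Lipschitz, positively homogeneous of degree one, and nondecreasing in $A$ and in $p$. Hence
\begin{equation}\label{Vb}
V_p(A)\le|A|^pV_p(I),\qquad V_p(A)=0\ \mbox{ if }F(A)\le0.
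\end{equation}

\begin{thm}\label{t:dens}
We have $p_F\le n$. There is $C=C(n,\lambda,\Lambda)$ such that every invariant density satisfies
\begin{equation}\label{end}
\int_Em\,dx\le C|E|^{1/p_F}\quad\mbox{for all Borel sets }E\subset\T^n.
\end{equation}
Moreover, for $1<p<\infty$ the following are equivalent:
\begin{itemize}
\item[(i)] $p>p_F$;
\item[(ii)] $V_p(I)>0$;
\item[(iii)] the invariant densities are uniformly bounded in $L_{p'}(\T^n)$.
\end{itemize}
In this case $V_p(A)\ge c(F(A)^+)^p$ for some $c>0$.
\end{thm}

We need the usual relaxation construction (cf.\ \cite{Da}).

\begin{lem}\label{l:relax}
Let $\Omega$ be a ball or a cube and $1\le p<\infty$. Let $\Psi(x,X)\ge0$ be Lipschitz in $X$ uniformly in $x$, and continuous in $x\in\overline\Omega$ uniformly in $X$. Put
\[
\widehat\Psi(x,A)=\inf_{\phi\in C^2(\T^n)}\|\Psi(x,A+D^2\phi(\cdot))\|_{L_p(\T^n)}.
\]
For $u\in C^2(\overline\Omega)$ there are $\psi_j\in C_0^\infty(\Omega)$ with $\psi_j\to0$ in $C^1$ and
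\[
\limsup_{j\to\infty}\|\Psi(x,D^2u+D^2\psi_j)\|_{L_p(\Omega)}\le\|\widehat\Psi(x,D^2u)\|_{L_p(\Omega)}.
\]
\end{lem}
\begin{proof}
The function $\widehat\Psi$ has the same continuity properties as $\Psi$. Filling $\Omega$, up to a small measure, with finitely many small disjoint cubes, we reduce to the case where $\Psi$ is independent of $x$ and $D^2u=A$ is constant. Take a smooth, almost optimal $\phi$ and a cutoff $0\le\eta\le1$, and set $\psi=N^{-2}\eta(x)\phi(Nx)$. Then $D^2\psi=\eta D^2\phi(Nx)+O(1/N)$. Choose $\eta$ so that $|\{\eta\ne1\}|$ is small, depending on $\phi$, and then let $N\to\infty$.
\end{proof}

Taking $\Psi=F^+$ and $\Omega=(0,1)^n$, we obtain
\begin{equation}\label{qc}
V_p(A)\le\int_{\T^n}V_p(A+D^2\phi)\,dx\quad\mbox{for }\phi\in C^2(\T^n).
\end{equation}
Functions $\phi$ of $x\cdot\xi$ show that $V_p$ is convex in the direction $\xi\otimes\xi$ for $\xi\in\mathbb Z^n$. By continuity this holds for all $\xi\in\R^n$.

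\begin{proof}[Proof of Theorem \ref{t:dens}]
\emph{Step 1: duality.} Let $0\le g\in C^\infty(\T^n)$ and solve $F(D^2\phi)=g-c$. Since $L\phi\ge F(D^2\phi)$, we have $0\le\int gm\le c$ for every invariant density. Put
\[
c'=c/(n\Lambda),\qquad Z(x)=c'I+D^2\phi(x).
\]
Then $F(Z)\le g$, and therefore
\begin{equation}\label{dual}
(c')^pV_p(I)\le\|g\|_{L_p(\T^n)}^p.
\end{equation}
Thus (ii) implies (iii). Conversely, given $A$, $\psi$, and $\beta>0$, \eqref{super} with $Y=0$ yields $a$ with $a:(A+D^2\psi)\le F(A+D^2\psi)+\beta$. Its invariant density satisfies
\[
F(A)\le\int m\,a:(A+D^2\psi)\,dx\le\|m\|_{L_{p'}}\|F(A+D^2\psi)^+\|_{L_p}+\beta.
\]
So (iii) implies the last assertion, and hence (ii). Clearly (i) implies (ii).

\emph{Step 2: $p_F\le n$.} Every vector is the slope of a supporting plane of $|x|^2/2+\psi$ when $\psi$ is periodic. At contact points, $\det(I+D^2\psi)\le(F(I+D^2\psi)/(n\lambda))^n$. The area formula on $\T^n$ gives $V_n(I)\ge(n\lambda)^n$.

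\emph{Step 3: the endpoint.} Suppose in Step 1 that $0\le g\le1$, and let $U=\{g>0\}$. Outside $U$ we have $F(Z)\le0$. By \eqref{qc} and \eqref{Vb},
\[
(c')^pV_p(I)\le\int_{\T^n}V_p(Z)\,dx\le V_p(I)\int_U|Z|^pdx.
\]
For $p>p_F$ we can cancel $V_p(I)$. Letting $p\downarrow p_F$, we get
\[
c'\le\|Z\|_{L_{p_F}(U)}\le|U|^{1/p_F-1/(2n)}\|Z\|_{L_{2n}(\T^n)}.
\]
Caffarelli's estimate, applied to $N^{-2}\phi(Nx)$ with $N\to\infty$, gives $\|D^2\phi\|_{L_{2n}}\le C\|g-c\|_{L_{2n}}$. Also $c\le C\|g\|_{L_{2n}}$ by \eqref{dual} and Step 2. Hence $\|Z\|_{L_{2n}}\le C|U|^{1/(2n)}$, and $\int gm\le c\le C|U|^{1/p_F}$. This proves \eqref{end} for compact $E$, and so for all Borel sets.

\emph{Step 4: (iii) implies (i).} Constants in this step may depend on the bound in (iii). We claim that every invariant density satisfies, on all balls of $\R^n$,
\begin{equation}\label{RH}
\|m\|_{p',B_r(x)}\le C\|m\|_{1,B_{4r}(x)}.
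\end{equation}
By Gehring's lemma \cite[Chapter V]{Gi}, the densities are then uniformly bounded in $L_{q'}$ for some $q<p$. Step 1 then gives $p_F\le q<p$.

To prove \eqref{RH}, rescale so that $B_{4r}(x)=B_{1/4}$. Extend the rescaled coefficients from $B_{1/4}$ to an element of $C^\infty(\T^n;\A)$. For $0\le g\in C_0^\infty(B_{1/16})$, let $h,\gamma$ be given by \eqref{corr} for the extension. By (iii), $\gamma\le C\|g\|_{L_p}$. Outside $B_{1/16}$ we have $Lh=\gamma\ge0$, so the local maximum principle gives $h\le C\gamma$ in $B_{7/32}\setminus B_{3/32}$. Use $\int mL(\zeta^2h^2)=0$, where $\zeta$ is a cutoff supported in this annulus. We obtain
\[
\int_{B_{3/16}\setminus B_{1/8}}m|Dh|^2dx\le C\gamma^2\int_{B_{1/4}}m\,dx.
\]
Next use $\int mL(\eta h)=0$, where $\eta\in C_0^\infty(B_{3/16})$ equals $1$ in $B_{1/8}$. This gives $\int gm\le C\gamma\int_{B_{1/4}}m$, and \eqref{RH} follows by duality.
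\end{proof}

\section{$W^2_p$ estimates}
We return to a general concave $F$. For $x\in B_{1/2}$, set
\[
(D^2u)^\#(x)=\sup_{r\le1/4}\,\inf_{X\in\Sy}\|D^2u-X\|_{\delta,B_r(x)},\qquad\M_pg(x)=\sup_{r\le1/2}[g]_{p,B_r(x)}.
\]

\begin{thm}\label{t:main}
There are $\delta\in(0,1)$ and $C>0$, depending only on $n,\lambda,\Lambda$, such that every solution $u\in C^2(\overline{B_1})$ of \eqref{eq} satisfies
\[
(D^2u)^\#\le C\big(\M_1f^++\M_{p_F}f^-+\|u\|_{L_1(B_1)}\big)\quad\mbox{in }B_{1/2}.
\]
\end{thm}

\begin{cor}\label{c:main}
Let $u\in C^2(\overline{B_1})$ solve \eqref{eq}.
\begin{itemize}
\item[(a)] If $p_F<p<\infty$, then \eqref{CZ} holds.
\item[(b)] $\|D^2u\|_{L_{p_F,\infty}(B_{1/2})}\le C(\|f\|_{L_{p_F,1}(B_1)}+\|u\|_{L_1(B_1)})$.
\item[(c)] If $f\ge0$, then \eqref{CZ} holds for all $1<p<\infty$, and
\[
\|D^2u\|_{L_{1,\infty}(B_{1/2})}\le C\big(\|f\|_{L_1(B_1)}+\|u\|_{L_1(B_1)}\big).
\]
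\end{itemize}
\end{cor}

In the next three lemmas, $u\in C^2(\overline{B_1})$ solves \eqref{eq}. The first one removes $f^-$ by a barrier, which may be large in $L_\infty$.

\begin{lem}\label{l:bar}
Let $\beta>[f^-]_{p_F,B_1}$. There are $L=a(x):D^2$, with $a$ smooth and $\A$-valued, and $w\in C^2(\overline{B_1})$, such that
\[
w\ge0,\qquad Lw\le0,\qquad\|w\|_{\varepsilon,B_1}\le C\beta,
\]
and, for every function $v$ which is $C^2$ in an open subset of $B_1$,
\begin{equation}\label{lin}
L(u+w-v)\le-F(D^2v)\quad\mbox{in that subset}.
\end{equation}
\end{lem}
\begin{proof}
After a dilation we may work in $B=B_{1/4}$. Take $a$ from \eqref{super} with $X=D^2u$. Then
\[
L(u-v)\le f^-+\beta-F(D^2v).
\]
Extend $a$ to an element of $C^\infty(\T^n;\A)$, with invariant density $m$. Applying \eqref{end} to level sets, we get $\int_B(f^-+\beta)m\le C\beta$. Choose $0\le g\in C^\infty(\T^n)$ with $g\ge f^-+\beta$ in $B$ and $\gamma=\int gm\le C\beta$. With $h$ from \eqref{corr}, the function
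\[
w=h+\frac{\gamma}{2n\lambda}\Big(\frac1{16}-|x|^2\Big)
\]
satisfies $Lw\le-g$ in $B$ and has the required properties.
\end{proof}

The second lemma sharpens the $W^2_\delta$ estimate of \cite{L,C,DK}.

\begin{lem}\label{l:delta}
There is $\delta=\delta(n,\lambda,\Lambda)\in(0,1)$ such that
\[
\|D^2u\|_{\delta,B_{1/2}}\le C\big(\|u\|_{1,B_1}+[f^-]_{p_F,B_1}\big).
\]
\end{lem}
\begin{proof}
Suppose first that $z\ge0$, $Lz\le0$ in $B_{3/4}$, and $\|z\|_{\varepsilon,B_{3/4}}\le1$. Let $\chi\le2$ be smooth, concave and nondecreasing, with $\chi(s)=s$ for $s\le1$. Then $z_t=t\chi(z/t)$ satisfies $Lz_t\le0$ and $0\le z_t\le2t$. By \eqref{DK},
\[
|B_{1/2}\cap\{|D^2z|>t^2\}|\le|B_{1/2}\cap\{z\ge t\}|+|B_{1/2}\cap\{|D^2z_t|>t^2\}|\le C(t^{-\varepsilon}+t^{-\delta_0}).
\]
Hence $\|D^2z\|_{\delta,B_{1/2}}\le C$ for $\delta=\min\{\varepsilon,\delta_0\}/3$.

Now take $L,w$ from Lemma \ref{l:bar}. By \eqref{lin} with $v=0$, we have $L(u+w)\le0$. Since $(u+w)^-\le u^-$, the local maximum principle gives $u+w\ge-C\|u\|_{1,B_1}$ in $B_{3/4}$. Apply the first paragraph to multiples of $w$ and of $u+w+C\|u\|_{1,B_1}$, subtract, and let $\beta\downarrow[f^-]_{p_F,B_1}$.
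\end{proof}

For a ball $B$, put
\[
\mathcal D(B)=\|f^+\|_{1,B}+[f^-]_{p_F,B}.
\]
The third lemma explains why $f^+$ is needed only in $L_1$.

\begin{lem}\label{l:app}
For each $\theta>0$ there is $\eta=\eta(\theta,n,\lambda,\Lambda)>0$ with the following property. If $\|u\|_{1,B_1}\le1$ and $\mathcal D(B_1)<\eta$, then there is a solution of $F(D^2h)=0$ in $B_{1/2}$ with
\[
\|h\|_{C^{2,\alpha}(B_{1/4})}\le C,\qquad\|u-h\|_{1,B_{1/4}}\le\theta.
\]
The constants $\alpha$ and $C$ do not depend on $\theta$.
\end{lem}
\begin{proof}
Let $a_0$ be a supergradient of $F$ at $0$. Then $a_0:D^2u\ge-f^+$, so $|a_0:D^2u|\le a_0:D^2u+2f^+$. As in \cite[Section 4]{DK}, integration against a cutoff gives
\begin{equation}\label{L1}
\|a_0:D^2u\|_{L_1(B_{15/16})}\le C\big(\|f^+\|_{L_1(B_1)}+\|u\|_{L_1(B_1)}\big).
\end{equation}
By the constant coefficient theory, $\|Du\|_{L_1(B_{7/8})}\le C$.

Let $\rho<1/8$, $\eta=\rho^{n+1}$, and $v=u^\rho$. Then
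\[
\|u-v\|_{1,B_{3/4}}\le C\rho,\qquad\|v\|_{n/(n-1),B_{3/4}}\le C.
\]
By concavity and Jensen's inequality,
\[
-F(D^2v)\le(f^+)^\rho\le C\rho^{-n}\eta=C\rho\quad\mbox{in }B_{3/4}.
\]
Take $L,w$ from Lemma \ref{l:bar} with $\beta=\eta$. Then $L(u+w-v)\le C\rho$ and $(u+w-v)^-\le|u-v|$. The local maximum principle gives
\begin{equation}\label{low}
u+w\ge v-C\rho\quad\mbox{in }\overline{B_{1/2}}.
\end{equation}

Let $h$ solve $F(D^2h)=0$ in $B_{1/2}$, with $h=v$ on $\partial B_{1/2}$. Comparison with $v+C\rho(|x|^2-1/4)$ gives $h\ge v-C\rho$. On the other hand, $L(u+w-h)\le0$ by \eqref{lin}. So \eqref{low} and the minimum principle give $h\le u+w+C\rho$. Therefore
\[
|h-v|\le|u-v|+w+C\rho,\qquad\|h-v\|_{\varepsilon,B_{1/2}}\le C\rho.
\]
In particular $\|h\|_{\varepsilon,B_{1/2}}\le C$. The local maximum principle and the Evans--Krylov estimate then bound $h$ in $C^{2,\alpha}(B_{1/4})$. Interpolating between $L_\varepsilon$ and $L_{n/(n-1)}$, we get $\|h-v\|_{1,B_{1/4}}\le C\rho^\vartheta$ for some $\vartheta=\vartheta(n,\varepsilon)>0$. It remains to take $\rho$ small.
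\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For $x\in B_{1/2}$ and $r\le1/2$, let
\[
E(r)=\inf_Pr^{-2}\|u-P\|_{1,B_r(x)},
\]
where $P$ runs over the polynomials of degree at most two with $F(D^2P)=0$. We claim that, for some $\kappa=\kappa(n,\lambda,\Lambda)<1/4$,
\begin{equation}\label{decay}
E(\kappa r)\le\tfrac12E(r)+C\mathcal D(B_r(x)).
\end{equation}
By scaling, take $x=0$ and $r=1$. Fix $P$ and $t>\max\{\|u-P\|_{1,B_1},\mathcal D(B_1)/\eta\}$. Lemma \ref{l:app} applies to $(u-P)/t$ and the operator \eqref{shift} with $Y=D^2P$. Let $P'$ be the second order Taylor polynomial of $h$ at $0$. Then $F(D^2(P+tP'))=0$ and
\[
\|u-P-tP'\|_{1,B_\kappa}\le Ct(\kappa^{2+\alpha}+\kappa^{-n}\theta)\le t\kappa^2/2,
\]
if we choose first $\kappa$ and then $\theta$ small. This proves \eqref{decay}.

Since $E(1/2)\le C\|u\|_{L_1(B_1)}$, iteration of \eqref{decay} gives
\[
\sup_{r\le1/2}E(r)\le C\Big(\|u\|_{L_1(B_1)}+\sup_{r\le1/2}\mathcal D(B_r(x))\Big).
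\]
Finally, Lemma \ref{l:delta}, applied to $u-P$ in $B_{2r}(x)$, gives
\[
\inf_{X\in\Sy}\|D^2u-X\|_{\delta,B_r(x)}\le C\big(E(2r)+\mathcal D(B_{2r}(x))\big).
\]
Combining the last two inequalities, we obtain the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For $p>q$, the operator $\M_q$ is bounded on $L_p$, because $\M_qg\le C(\M_1|g|^s)^{1/s}$ for $q<s<p$. It also maps $L_{q,1}$ into $L_{q,\infty}$, as observed by Stein \cite{St}. Indeed, if $B^i$ are disjoint balls with $[g]_{q,B^i}>t$, then Minkowski's inequality gives
\[
t\Big(\sum_i|B^i|\Big)^{1/q}\le\Big(\sum_i\|g\|_{L_{q,1}(B^i)}^q\Big)^{1/q}\le\|g\|_{L_{q,1}(B_1)},
\]
and Vitali's lemma applies.

Let $G=|D^2u|^\delta$, and let $Q\subset B_{1/2}$ be a cube of diameter $1/4$. The dyadic sharp function $G^\#$ of $G$ in $Q$ is at most $C((D^2u)^\#)^\delta$. The Fefferman--Stein good-$\lambda$ inequality \cite[Section 3.4]{Gr} gives
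\[
\|G\|_Y\le C\big(\|G^\#\|_Y+\|G\|_{L_1(Q)}\big)
\]
for $Y=L_{p/\delta}(Q)$ and $Y=L_{p/\delta,\infty}(Q)$, $p\ge1$. The last term is controlled by Lemma \ref{l:delta}. Theorem \ref{t:main} now gives all the assertions with $Q$ in place of $B_{1/2}$. Scaling and covering complete the proof.
\end{proof}

\section{Structure of Critical Exponents}
\subsection{Failure of the estimates}
\begin{thm}\label{t:fail}
\begin{itemize}
\item[(a)] Suppose $p_F>1$. Let $1\le p\le p_F$ and $1<r<\infty$. There is no constant $C$ such that
\[
\|D^2u\|_{L_r(B_{1/2})}\le C\big(\|F(D^2u)\|_{L_p(B_1)}+\|u\|_{L_\infty(B_1)}\big)
\]
for all $u\in C^\infty(\overline{B_1})$. In particular, \eqref{CZ} fails for $1<p\le p_F$.
\item[(b)] If $F=F_\infty$, then \eqref{CZ} holds for $p=1$ if and only if $\A$ spans $\Sy$.
\end{itemize}
\end{thm}

\begin{prop}\label{p:dense}
Let $F=F_\infty$, $p_F>1$, and $1\le p\le p_F$. Let $\Omega$ be a ball or a cube. Suppose that $u\in C^2(\overline\Omega)$, $f\in C(\overline\Omega)$, and $-F(D^2u)\le f$. Then there are $\psi_j\in C_0^\infty(\Omega)$ such that $\psi_j\to0$ in $C^1$ and $-F(D^2(u+\psi_j))\to f$ in $L_p(\Omega)$.
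\end{prop}
\begin{proof}
We use Lemma \ref{l:relax} with $\Psi=|F(X)+f(x)|$. It suffices to show that, if $F(A)\ge b$, then $\|F(A+D^2\phi)-b\|_{L_p(\T^n)}$ can be made arbitrarily small.

By Theorem \ref{t:dens}, $V_{p_F}(I)=0$. So $V_p\equiv0$ by \eqref{Vb}. Take $s\ge0$ with $n\lambda s\ge-b$. Since $V_p(A+sI)=0$, there are a periodic $\psi$ and a smooth periodic $g\ge0$, as small as we wish in $L_p$, such that
\[
F(A+D^2\psi)\le F(A+sI+D^2\psi)-n\lambda s\le b+g.
\]
The constant $c(A,b+tg)$ in \eqref{cell} is continuous in $t$. It equals $b-F(A)\le0$ at $t=0$, and it is nonnegative at $t=1$. Hence $F(A+D^2\phi)=b+tg$ for some $t\in[0,1]$ and some periodic $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fail}]
(a) If the estimate holds for $F$, then it holds for $F_\infty$: apply it to $tu$ and let $t\to\infty$. So assume $F=F_\infty$. The convex function $u=(x_1^2+s^2)^{1/2}$ satisfies $-F(D^2u)\le0$. Apply the estimate to $u+\psi_j$, with $\psi_j$ from Proposition \ref{p:dense} for $f=0$. By weak lower semicontinuity,
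\[
\|D^2u\|_{L_r(B_{1/2})}\le C\|u\|_{L_\infty(B_1)}.
\]
This is false as $s\to0$, because $r>1$.

(b) Since $F=F_\infty$, \eqref{L1} holds for every $a_0\in\A$. If $\A$ spans $\Sy$, this gives \eqref{CZ} for $p=1$. Otherwise, let $\Pi\ne\mathrm{Id}$ be the orthogonal projection onto the span of $\A$. Then $|F(X)|\le C|\Pi X|$. By scaling, \eqref{CZ} would imply $\|D^2u\|_{L_1}\le C\|\Pi D^2u\|_{L_1}$ for all $u\in C_0^\infty(\R^n)$. By Ornstein's theorem \cite{O}, every second derivative would then be a linear combination of the components of $\Pi D^2$. This contradicts $\Pi\ne\mathrm{Id}$.
\end{proof}

\subsection{Values of the Critical Exponent}
For $0<\rho<1$ and $0\le j\le n$, the Krawtchouk polynomials are
\[
\Kr_j(x;\rho)=\sum_{r=0}^j\binom jr\frac{x(x-1)\cdots(x-r+1)}{n(n-1)\cdots(n-r+1)}\,(-\rho)^{-r}.
\]
They are orthogonal for the binomial distribution on $\{0,\dots,n\}$. Their zeros are simple and lie in $(0,n)$, and they interlace as $j$ increases. There is an integer strictly between any two consecutive zeros. See \cite[Sections 2.82, 3.3, 3.41]{Sz}.

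Let $K=\Lambda/\lambda$ and $\rho_j=jK/(jK+n-j)$. Let $z_j$ be the smallest zero of $\Kr_j(\cdot\,;\rho_j)$, and put
\[
p_*=p_*(K)=\max_{1\le j\le n-1}z_j.
\]
Note that $z_1=nK/(K+n-1)$ is the largest Pucci exponent. The numbers $z_j$ already occur in the maximum principle of \cite{CTW}. For positive definite $a$ and $B$, let $e_{\max}(aB)$ and $e_{\min}(aB)$ be the extreme eigenvalues of $aB$.

\begin{thm}\label{t:val}
\begin{itemize}
\item[(a)] For every $F$,
\[
p_F\ge\inf_{B>0}\,\max_{a\in\A}\frac{n\,e_{\max}(aB)}{\Tr(aB)},
\]
with equality when $n=2$. Moreover, $p_F=1$ if and only if all elements of $\A$ are proportional.
\item[(b)] For $F=\P^-$ we have $p_F=p_*$. Consequently, if $\lambda<\Lambda$ and $1\le p<\infty$, then \eqref{CZ} holds for $\P^-$ if and only if $p=1$ or $p>p_*$.
\end{itemize}
\end{thm}

For the upper bound in (b) we use a function from \cite{CTW}. Let $\sigma_l$ be the elementary symmetric functions and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We identify symmetric functions of a vector with functions of a matrix. For a vector $x$ of any length, $\mu>0$, and a noninteger $q$, put
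\[
S_q(x;\mu)=\sum_l(-1)^{\lfloor q\rfloor-l}\frac{\mu^{q-l}}{q-l}\,\sigma_l(x).
\]
Write $x|i$ for $x$ with the $i$th entry deleted. Direct differentiation gives
\begin{equation}\label{S}
\partial_iS_q(x;\mu)=S_{q-1}(x|i;\mu),\qquad\partial_\mu S_q(x;\mu)=(-1)^{\lfloor q\rfloor}\mu^{q-1}\prod_i(1-x_i/\mu).
\end{equation}

Let $1\le k\le n-1$ and $k<p<k+1$. Let $x_{(k)}$ be the $k$th largest entry of $x$; it is positive in $\Gamma_k$. On $\overline{\Gamma_k}$, define $H_p(x)=S_p(x;x_{(k)})$ if $x_{(k)}>0$, and $H_p(x)=0$ otherwise. We quote the following facts from \cite[Propositions 3.2 and 4.2, and Section 5]{CTW}. None of them requires $p>n/2$.

\begin{prop}\label{p:CTW}
\begin{itemize}
\item[(i)] $H_p$ is continuous and homogeneous of degree $p$, and $H_p\le C\sigma_k^{p/k}$ on $\overline{\Gamma_k}$.
\item[(ii)] If $z\in C^{1,1}(\overline{B_1})$, $D^2z\in\overline{\Gamma_k}$ a.e., and $z=0$ on $\partial B_1$, then
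\[
\int_{B_1}H_p(D^2z)\,dx\ge c(n,p)\int_{\partial B_1}z_\nu^p\,dS,\qquad c(n,p)>0.
\]
\item[(iii)] If $h\in C^\infty(\overline{B_1})$ is positive on $\partial B_1$ and $t>0$, then there is $z\le h$ as in (ii) with $\sigma_k(D^2z)=t^k$ in $\{z<h\}$.
\end{itemize}
\end{prop}

The next lemma reduces the sign of $H_p$ to vectors with two distinct entries.

\begin{lem}\label{l:schur}
On $\Omega_p=\{x\in\Gamma_k:H_p(x)>0\}$ we have
\[
\partial_iH_p>0,\qquad(x_i-x_j)(\partial_iH_p-\partial_jH_p)\le0.
\]
\end{lem}
\begin{proof}
Since $\partial_\mu S_p(x;x_{(k)})=0$, the function $H_p$ is $C^1$ in $\Gamma_k$, and $\partial_iH_p=S_{p-1}(x|i;x_{(k)})$. When $x_i$ increases, $x_{(k)}$ moves only while exactly $k-1$ entries of $x|i$ exceed it. By \eqref{S}, $\partial_iH_p$ is therefore nondecreasing in $x_i$. Decreasing $x_i$, we reach $\partial\Gamma_k$, where $H_p\le0$. Hence $\partial_iH_p>0$ in $\Omega_p$.

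Order the entries so that $x_1\ge\dots\ge x_n$, and let $i<j$. We have
\[
\partial_iH_p-\partial_jH_p=(x_j-x_i)S_{p-2}(x|ij;x_k),
\]
so we must show that the last factor is positive. If $k=1$, it equals $\int_0^{1/x_1}s^{1-p}\prod_{l\ne i,j}(1-sx_l)\,ds>0$.

Let $k\ge2$ and $y=x|i$. Then $y\in\Gamma_{k-1}$ and $S_{p-1}(y;x_k)>0$. If $i<k$, then $y_{(k-1)}=x_k$, so $y\in\Omega_{p-1}$. The first paragraph, applied to $y$, gives $S_{p-2}(x|ij;x_k)>0$.

If $i\ge k$, then $y_{(k-1)}=x_{k-1}$. For $\mu\in(x_k,x_{k-1})$, exactly $k-1$ entries of $y$, and of $x|ij$, exceed $\mu$. By \eqref{S}, on this interval $S_{p-1}(y;\cdot)$ is nondecreasing and $S_{p-2}(x|ij;\cdot)$ is nonincreasing. Hence $y\in\Omega_{p-1}$ again, and
\[
S_{p-2}(x|ij;x_k)\ge S_{p-2}(x|ij;x_{k-1})>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:val}]
We may assume $F=F_\infty$. We begin with (b).

\emph{Step 1: $p_F\le p_*$.} Take a noninteger $p\in(p_*,n)$, let $k=\lfloor p\rfloor$, and choose $K'>K$ with $p>p_*(K')$. We claim that
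\begin{equation}\label{cone}
\sum_ix_i^+\ge K'\sum_ix_i^-\quad\mbox{for }x\in\Omega_p.
\end{equation}
Suppose that this fails for some $x\in\Omega_p$ with $j$ negative entries. Then $1\le j\le n-k$. Replace the negative entries by their mean, and the other entries by their mean. The new vector is a limit of successive averagings of two entries, so by Lemma \ref{l:schur} it lies in $\Omega_p$. After rescaling it and raising its negative entries, we find that
\[
y=(1,\dots,1,-s,\dots,-s)\in\Omega_p,\qquad s=\frac{n-j}{jK'},
\]
where $-s$ occurs $j$ times.

Let $\rho=1/(1+s)$, and let $\mathbf 1_N=(1,\dots,1)\in\R^N$. Partial fractions give
\[
S_q(\mathbf 1_N;1)=\frac{(-1)^{\lfloor q\rfloor+N}N!}{q(q-1)\cdots(q-N)}.
\]
In particular $S_p(\mathbf 1_n;1)>0$. Expanding about $\mathbf 1_n$ and using \eqref{S}, we obtain
\[
H_p(y)=S_p(\mathbf 1_n;1)\,\Kr_j(p;\rho),\qquad\sigma_l(y)=\binom nl\Kr_j(l;\rho).
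\]
Thus $\Kr_j(\cdot\,;\rho)$ is positive at $0,1,\dots,k$ and at $p$. But its first zero is less than $p$, and an integer separates this zero from the next one, if there is one. This contradiction proves \eqref{cone}.

Since $K'>K$, \eqref{cone} gives $\P^-(X)\ge c|X|$ wherever $H_p(X)>0$. Hence
\begin{equation}\label{HP}
H_p(X)\le C(\P^-(X)^+)^p\quad\mbox{on }\overline{\Gamma_k}.
\end{equation}
Given $\phi\in C^\infty(\T^n)$ and a large $N$, apply Proposition \ref{p:CTW}(iii) to
\[
h=\tfrac12|x|^2-\tfrac38+N^{-2}\phi(Nx).
\]
The function $z$ is subharmonic and nonpositive, and $z\le-1/8$ in $B_{1/2}$. So
\[
\int_{\partial B_1}z_\nu\,dS\ge\int_{B_1}(1-|x|^2)\Delta z\,dx=-2n\int_{B_1}z\,dx\ge c>0.
\]
We have $D^2z=D^2h$ a.e.\ in $\{z=h\}$. By Proposition \ref{p:CTW}(i), (ii) and \eqref{HP},
\[
c\le\int_{B_1}H_p(D^2z)\,dx\le C\int_{B_1}\big(\P^-(I+D^2\phi(Nx))^+\big)^pdx+Ct^p.
\]
Letting $t\to0$ and $N\to\infty$, we conclude that $V_p(I)>0$.

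\emph{Step 2: $p_F\ge p_*$.} This is an infinitesimal form of the splitting of diagonal matrices used in \cite{CTW}. Fix $p>p_F$ and $1\le j\le n-1$. Let $s=(n-j)/(jK)$ and $\rho=1/(1+s)=\rho_j$. Let $v_i$ be the value of $V_p$ at a diagonal matrix with $i$ entries $-s$ and $n-i$ entries $1$. Then $v_0>0$ and $v_j=0$.

For $t>1$, write each diagonal entry as a convex combination of $t$ and $-st$. The weight of the value of opposite sign is $\rho(1-1/t)$ for the entry $1$, and $(1-\rho)(1-1/t)$ for the entry $-s$. Since $V_p$ is convex in each diagonal entry,
\[
v_i\le t^p\big(v_i+(1-1/t)\mathcal Lv_i+O((t-1)^2)\big),
\]
where
\[
\mathcal Lv_i=\rho(n-i)(v_{i+1}-v_i)+(1-\rho)i(v_{i-1}-v_i).
\]
Letting $t\downarrow1$, we get $\mathcal Lv_i\ge-pv_i$ for $i<j$.

The numbers $\kappa_i=\Kr_i(z_j;\rho)$ are positive for $i<j$, and $\kappa_j=0$. Their three-term recurrence is $\mathcal L\kappa_i=-z_j\kappa_i$. At an index $i<j$ which maximizes $v_i/\kappa_i$, we have $v_i>0$ and $\mathcal Lv_i\le-z_jv_i$. Thus $p\ge z_j$, and $p_F=p_*$. The rest of (b) follows from Corollary \ref{c:main} and Theorem \ref{t:fail}.

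\emph{Step 3: proof of (a).} Let $p>p_F$. By Theorem \ref{t:dens}, $V_p(B)\ge c|B|^p$ for $B\ge0$. So $V_p(B)/(\det B)^{p/n}$ attains its minimum over $B>0$. Let $B$ be a minimizer. For $a\in\A$ and $\xi\ne0$, $V_p$ vanishes at $B-t\xi\otimes\xi$, where $t=(a:B)/(a\xi\cdot\xi)$. By minimality and convexity along this line, for small $s>0$,
\[
(1-sB^{-1}\xi\cdot\xi)^{p/n}V_p(B)\le V_p(B-s\xi\otimes\xi)\le(1-s/t)V_p(B).
\]
Hence $p(a:B)B^{-1}\ge na$, that is, $n\,e_{\max}(aB)\le p\Tr(aB)$. This proves the lower bound.

If $p_F=1$, then $e_{\max}(aB)/e_{\min}(aB)\to1$ along a sequence of matrices $B$, uniformly in $a\in\A$. This forces the elements of $\A$ to be proportional. Conversely, if $a(x)=t(x)a_0$, then $m$ is a multiple of $1/t$. So the invariant densities are uniformly bounded and $p_F=1$.

Finally, let $n=2$ and $B>0$, and put $K_B=\max_{a\in\A}e_{\max}(aB)/e_{\min}(aB)$. By Corollary \ref{c:main} and Theorem \ref{t:fail}, $p_F$ is invariant under linear changes of variables. So we may assume $B=I$. Then $F^+\ge c(\P^-)^+$ for the Pucci operator with constants $1$ and $K_B$. By (b),
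\[
p_F\le\frac{2K_B}{K_B+1}=\max_{a\in\A}\frac{2e_{\max}(aB)}{\Tr(aB)}.\qedhere
\]
\end{proof}

\section{Global estimates and Stability}
In this section $F=F_\infty$ and $\tau>0$. Following \cite{DK}, we consider
\begin{equation}\label{tor}
\tau u-F(D^2u)=f\quad\mbox{in }\T^n.
\end{equation}
For continuous $f$, let $u[f]$ be the strong solution. The next definition is modelled on the one used for divergence form equations \cite{BG}.

\begin{dfn}
Let $0\le f\in L_1(\T^n)$. An \emph{approximable solution} of \eqref{tor} is an $L_1$ limit of $u[f_j]$, where $0\le f_j\in C^\infty(\T^n)$ and $f_j\to f$ in $L_1$.
\end{dfn}

By a diagonal argument this notion is stable: if both the solutions and their nonnegative data converge in $L_1$, then the limit is an approximable solution. The point is to show that such a limit solves the equation.

We say that $u$ has the \emph{pointwise Hessian} $D^2u(x)=D^2P$ if $P$ is a polynomial of degree at most two and $\|u-P\|_{1,B_r(x)}=o(r^2)$. The pointwise Hessian exists a.e.\ if $a_0:D^2u$ is a measure for some constant $a_0>0$; see \cite{ABC}.

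\begin{thm}\label{t:torus}
\begin{itemize}
\item[(a)] Every $0\le f\in L_1(\T^n)$ has an approximable solution. Each approximable solution satisfies \eqref{tor} a.e.\ with its pointwise Hessian, and $D^2u[f_j]\to D^2u$ in measure. If $f$ is continuous, then $u=u[f]$.
\item[(b)] If $1<p<\infty$ and $0\le f\in L_p(\T^n)$, then \eqref{tor} has an approximable solution $u\in W^2_p(\T^n)$ with
\[
\tau\|u\|_{L_p(\T^n)}+\|D^2u\|_{L_p(\T^n)}\le C(n,\lambda,\Lambda,p)\|f\|_{L_p(\T^n)}.
\]
\item[(c)] Let $p_F>1$, $1\le p\le p_F$, and $f\in C(\T^n)$. Every $u\in C^2(\T^n)$ with $\tau u-F(D^2u)\le f$ is a $C^1$ limit of classical solutions of \eqref{tor} whose free terms converge to $f$ in $L_p$.
\end{itemize}
\end{thm}

By (c), if the data may change sign, then no notion of solution which includes classical solutions and is stable under $L_1$ convergence of the data can distinguish solutions from subsolutions.

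\begin{proof}
Part (c) is Proposition \ref{p:dense} in $(0,1)^n$, with $f-\tau u$ in place of $f$.

Let $0\le f_j\to f$ in $L_1$, with $f_j$ smooth, and put $u_j=u[f_j]$. Fix $a_0\in\A$. By comparison, $0\le u_j\le(\tau-a_0:D^2)^{-1}f_j$. Hence $\tau\|u_j\|_{L_p}\le\|f_j\|_{L_p}$ for all $p\ge1$. Also $a_0:D^2u_j\ge-f_j$, so $a_0:D^2u_j$ is bounded in $L_1$. Thus a subsequence of $u_j$ converges in $L_1$, and every limit $u$ has a pointwise Hessian a.e.

We remove the zeroth order term by Agmon's device of adding a variable. The function $U_j(x,y)=u_j(x)\cos(\sqrt\tau y)$ satisfies
\begin{equation}\label{agmon}
-F(D_x^2U_j)-\partial_y^2U_j=f_j\cos(\sqrt\tau y)\ge0\quad\mbox{for }|y|\le\tau^{-1/2}.
\end{equation}
This is a concave uniformly elliptic equation in $\R^{n+1}$. Apply Corollary \ref{c:main}(c) in the balls of radius $\tau^{-1/2}$ centered at $(x_0,0)$. Taking $p$th powers and integrating over $x_0\in\T^n$, we get
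\[
\|D^2u_j\|_{L_p}\le C\big(\|f_j\|_{L_p}+\tau\|u_j\|_{L_p}\big)\le C\|f_j\|_{L_p}.
\]
Taking mollifications of $f$ as $f_j$, we obtain (b).

Next we prove convergence in measure, which implies that \eqref{tor} holds a.e. By \eqref{agmon}, it suffices to do this locally, in any dimension, for solutions of $-F(D^2u_j)=f_j\ge0$ with $u_j\to u$ and $f_j\to f$ in $L_1$. Jensen's inequality and passage to the limit give $-F(D^2u^\rho)\le f^\rho$.

Let $x_0$ be a Lebesgue point of $f$ at which $u$ has a Taylor polynomial $P$ as above. Letting $\rho\to0$ at $x_0$, we find $b:=-F(D^2P)\le f(x_0)$. The function $u_j-P$ solves \eqref{eq} for the operator \eqref{shift} with $Y=D^2P$ and $t=1$, and its free term is $f_j-b$. Because $f_j\ge0$,
\[
(f_j-b)^-\le\min\{f(x_0),|f_j-f(x_0)|\}.
\]
Lemma \ref{l:delta} and the inequality $p_F<2n$ give, with $B=B_r(x_0)$,
\[
\limsup_{j\to\infty}\|D^2u_j-D^2P\|_{\delta,B_{r/2}(x_0)}\le Cr^{-2}\|u-P\|_{1,B}+Cf(x_0)^{1-\frac1{2n}}\|f-f(x_0)\|_{1,B}^{\frac1{2n}}.
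\]
The right-hand side tends to $0$ with $r$. Moreover, $D^2u$ is approximately continuous a.e. So for each $\theta>0$, almost every point is the center of arbitrarily small balls $B$ with
\[
\limsup_{j\to\infty}|B\cap\{|D^2u_j-D^2u|>\theta\}|\le\theta|B|.
\]
Vitali's covering theorem now gives convergence in measure.

Finally, let $f$ be continuous. Since $\tau u^\rho-F(D^2u^\rho)\le f^\rho$ and $f^\rho\to f$ uniformly, comparison gives $u\le u[f]$. On the other hand, $u_j\ge u[\min\{f_j,f\}]$ and $\min\{f_j,f\}\to f$ in $L_n$. The Aleksandrov estimate then gives $u\ge u[f]$.
\end{proof}

\begin{rem}
The largest subsolution constructed in \cite[Section 4]{DK} is a limit of solutions with mollified data. For $0\le f\in L_1(\T^n)$ it is therefore an approximable solution. So it satisfies \eqref{tor} a.e., without the assumption $u\in W^2_1$ made there, and it belongs to $W^2_p$ whenever $f\in L_p$ with $1<p<\infty$. We do not know whether approximable solutions are unique for all such $f$. Nor do we have a closed formula for $p_F$ for a general $F$ when $n\ge3$.
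\end{rem}

\end{document}
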